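\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\g}{\mathsf{g}}

\title{The Yang--Lee Edge of Hierarchical Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Yang--Lee edge singularity of Dyson's hierarchical model in every effective dimension $d>0$. The results hold for Ising, $\phi^4$ and $O(m)$ spins, at every temperature at which the zeros of the partition function have a gap. The number of zeros per site within distance $\varepsilon$ of the edge is of order $\varepsilon^{1+\sigma}$, with $\sigma=(d-2)/(d+2)$ for $d<6$ and $\sigma=1/2$ for $d>6$. For $d=6$ it is of order $\varepsilon^{3/2}|\log\varepsilon|^{1/4}$. This proves, for the hierarchical model, the prediction of Fisher (1978). Adapting a single-crossing argument of Bowden, Gazi, de Gier and Taylor (2026), we show that for $d<6$ the zeros seen from the edge converge to a configuration which is independent of the temperature and of the spin distribution, and which is fixed by the renormalisation group. For $d\ge6$ and scalar spins the limit is the zero set of the Airy function. The proofs are non-perturbative and rest on a comparison principle for the Gibbs entropy of the zeros.
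\end{abstract}

\maketitle

\section{Introduction}

The partition function of a ferromagnet is an entire function of the applied magnetic field, and the theorem of Lee and Yang \cite{LY} places its zeros on the imaginary axis. We write the field as $i\xi$, so that the zeros are real values of $\xi$. Above the critical temperature they keep away from the origin, and in the infinite volume limit they begin at a point $x_c>0$, the {\it Yang--Lee edge}. Kortman and Griffiths \cite{KG} observed that their density is singular there, behaving like a power $(\xi-x_c)^\sigma$. Fisher \cite{Fisher} argued that the edge is a critical point in its own right, described by a cubic field theory with imaginary coupling. According to this theory $\sigma$ is universal, it equals $1/2$ above six dimensions, and below six dimensions
\begin{equation}\label{eq:fisher}
\sigma=\frac{d-2+\eta}{d+2-\eta},
\end{equation}
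where $\eta$ is the anomalous dimension of the field.

In Dyson's hierarchical model \cite{Dyson} the dimension is a continuous parameter and the field has no anomalous dimension, so \eqref{eq:fisher} becomes an explicit conjecture. The edge of this model was studied numerically by Baker, Fisher and Moussa \cite{BFM}. As the volume grows from $b^{n-1}$ to $b^n$ sites, two things happen to the zeros.
\begin{enumerate}
\item We place $b$ copies of the system side by side. This raises the partition function to the power $b$, so every zero is repeated $b$ times.
\item We couple the copies. The partition function then follows the backward heat equation for a time proportional to $b^{-\alpha n}$, where $\alpha=1+2/d$. The repeated zeros split, and all the zeros repel one another.
\end{enumerate}
The first mechanism creates clusters and the second smooths them out. The problem is to decide which of them prevails at the edge, and to describe the outcome.

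We build on an argument which Bowden, Gazi, de Gier and Taylor \cite{BGGT} used for the front of a blockchain mining process. They pin successive profiles at a common point, and use the one-sided structure of their equations to show that consecutive profiles cross only once. The pinned profiles are then monotone, and hence converge. The backward heat equation has no such property, so the argument does not apply to the partition function. We apply it instead to the Laplace transform $Z(r)$ of the empirical measure of the zeros. Single crossing of these transforms is equivalent to an ordering of the entropies $S=\log Z-rZ'/Z$, and $S$ satisfies an equation of the form (Proposition~\ref{prop:eq})
\begin{equation}\label{eq:intro}
\partial_tS=\frac{Dr^2}{2}\Big(1-N\e^{S}(1-I)\Big)+\Err .
\end{equation}
Here $N$ is the volume, $D$ is the strength of the coupling, $\Err$ is a summable error, and $I$ is an increasing functional of the increments $S(r')-S(r)$ over $r'\le r$. Thus \eqref{eq:intro} is one-sided and preserves order. For a density proportional to $x^\sigma$ we have $I<1$ exactly when $\sigma<1/2$, and this is how six dimensions appear.

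Theorem~\ref{thm:edge} gives the edge exponent in all dimensions, together with the logarithmic correction at $d=6$, through bounds that are uniform in the volume. Theorem~\ref{thm:conv} shows that for $d<6$ the whole configuration of zeros near the edge has a universal limit. Theorem~\ref{thm:fixed} identifies this limit as a fixed point of the renormalisation group, and Theorem~\ref{thm:airy} gives the Airy limit for $d\ge6$. All of these results concern the hierarchical model, and we make no claim about $\mathbb Z^d$.

\subsection{Outline of paper} Section~\ref{sec:model} introduces the model and its zeros. In Section~\ref{sec:dyn} we describe the motion of the zeros and derive \eqref{eq:intro} and its comparison principle. Section~\ref{sec:edge} obtains the edge exponent from explicit barriers. Section~\ref{sec:conv} proves convergence in the frame of the first zero, and Section~\ref{sec:shape} identifies the limit. The appendix contains the facts that we need about the backward heat flow and the functional $I$.

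\section{Model: Hierarchical ferromagnets in an imaginary field}\label{sec:model}

\subsection{The model} Fix integers $b\ge2$ and $m\ge1$, an exponent $\alpha>1$ and an inverse temperature $\beta>0$. The {\it effective dimension} $d$ is defined by $\alpha=1+2/d$, so $d=6$ corresponds to $\alpha=4/3$. We write
\[
p:=\frac2\alpha=1+\frac{d-2}{d+2},\qquad D_n:=\beta b^{-\alpha n}.
\]

\subsubsection{Interaction} For each $k\le n$, divide $\Lambda_n=\{1,\dots,b^n\}$ into consecutive intervals of length $b^k$, called {\it $k$-blocks}. Each site $v$ carries a spin $\phi_v\in\R^m$, and $\phi_B:=\sum_{v\in B}\phi_v$. Given a single-spin law $\nu$ and a unit vector $e$, the Hamiltonian and the partition function are
\[
H_n:=-\frac12\sum_{k=1}^n b^{-\alpha k}\sum_{k\text{-blocks }B}|\phi_B|^2,
\qquad
\Xi_n(\xi):=\int \e^{-\beta H_n+i\xi\, e\cdot\phi_{\Lambda_n}}\prod_{v\in\Lambda_n}\nu(d\phi_v).
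\]

\subsubsection{Spins} We make the following assumption on $\nu$.
\begin{itemize}
\item[(H1)] The probability measure $\nu\ne\delta_0$ is $O(m)$-invariant, $\int\exp(|\phi|^\varkappa)\,d\nu<\infty$ for some $\varkappa>3$, and $\Xi_0$ has only real zeros.
\end{itemize}
This holds for Ising spins and for higher spins. It holds for the uniform measure on the sphere for every $m$, where $\Xi_0$ is a Bessel function, and for the scalar $\phi^4$ measure with any coupling \cite{SG}.

\subsubsection{Temperature} We also assume that the zero-field susceptibility is finite.
\begin{itemize}
\item[(H2)] $\chi:=\sup_n\chi_n<\infty$, where $\chi_n:=-b^{-n}\,\Xi_n''(0)/\Xi_n(0)$.
\end{itemize}
Proposition~\ref{prop:basic} shows that this is exactly the condition for the zeros to have a gap.

\subsection{Example: Ising spins} For Ising spins and $b=2$ we have $\Xi_0(\xi)=\cos\xi$ and $\Xi_1(\xi)=\frac12(1+\e^{2D_1}\cos2\xi)$. The double zero of $\Xi_0^2$ at $\pi/2$ has split into the two zeros $\pi/2\pm\frac12\arccos(\e^{-2D_1})$.

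\subsection{Recursion and zeros} Regard an even entire function of $\xi$ as a function of $\zeta\in\C^m$ through $\xi^2=\zeta\cdot\zeta$. Let $\g$ be a standard Gaussian vector in $\R^m$, and define
\begin{equation}\label{eq:rec}
\Xi_t(\zeta):=\E\Big[\Xi_{n-1}\big(\zeta+i\sqrt{(t-n+1)D_n}\,\g\big)^b\Big],\qquad n-1<t\le n .
\end{equation}
At $t=n$ this agrees with the earlier definition, since $\E\,\e^{-\sqrt D\,\g\cdot\phi}=\e^{D|\phi|^2/2}$. With
\[
N=N(t):=b^{\lceil t\rceil},\qquad D=D(t):=\beta N^{-\alpha},
\]
the function $\Xi_t$ starts each interval $(n-1,n]$ from $\Xi_{n-1}^b$, and on that interval it solves
\begin{equation}\label{eq:heat}
\partial_th=-\tfrac12D\,\Lap h,\qquad \Lap:=\partial_\xi^2+\frac{m-1}{\xi}\,\partial_\xi .
\end{equation}

\begin{prop}[Properties of the zeros]\label{prop:basic}
Assume {\rm(H1)}.
\begin{itemize}
\item[(i)] Each $\Xi_t$ is even and of order less than $3/2$, and has infinitely many zeros, all real. We denote the positive zeros of $\Xi_n$ by $x_{n,1}\le x_{n,2}\le\cdots$.
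\item[(ii)] Condition {\rm(H2)} holds if and only if $\inf_nx_{n,1}>0$, and it holds for all small $\beta$.
\item[(iii)] Under {\rm(H2)}, the measures $\mu_n:=b^{-n}\sum_j\delta_{x_{n,j}}$ converge vaguely to a measure $\mu$, and $\liminf_n\int x^{-2}\,d\mu_n>0$.
\end{itemize}
\end{prop}
\begin{proof}
See Appendix~\ref{app:basic}.
\end{proof}

From now on we assume (H1) and (H2). The edge is $x_c:=\inf\operatorname{supp}\mu$.

\section{Zero dynamics and the entropy equation}\label{sec:dyn}

\subsection{Splitting flows} To avoid infinite systems of ODEs, we work with finitely many zeros and prove estimates that do not depend on their number.

For a nonzero measure $\pi$ whose support is bounded below, let $Z(r):=\int\e^{-rx}\pi(dx)$, which we assume finite for $r>0$. Let $\langle\cdot\rangle_r$ be the average with respect to $\e^{-rx}\pi(dx)/Z(r)$. The {\it entropy} of $\pi$ is
\begin{equation}\label{eq:S}
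S(r):=\log Z(r)+r\langle x\rangle_r=-r^2\frac{d}{dr}\Big(\frac{\log Z(r)}{r}\Big).
\end{equation}

\begin{defn}[Splitting flow]\label{def:flow}
A {\it splitting flow} with constants $C_0>0$ and $\varrho\in(0,3/2)$ is a weakly continuous family of measures $\pi_t=N^{-1}\sum_{j=1}^{JN}\delta_{x_j(t)}$, $t\ge0$, where $J\ge1$ is an integer, with the following two properties. On each interval $(n-1,n]$ the points $x_1<x_2<\cdots$ are distinct and satisfy
\begin{equation}\label{eq:ode}
\dot x_j=D\sum_{k\ne j}\frac1{x_j-x_k}+V_t(x_j),\qquad -\delta(t)\le V_t'\le0\ \text{ on }[x_1,\infty),
\end{equation}
where $\delta(t):=C_0b^{(1-\alpha)t}$. The entropy $S(r,t)$ of $\pi_t$ satisfies $S(r,0)\le C_0+\varrho\log^+(1/r)$.
\end{defn}

\begin{prop}\label{prop:approx}
\begin{itemize}
\item[(i)] For all large $J$ there is a splitting flow, with constants independent of $J$, such that $x_j(n)\to x_{n,j}$ as $J\to\infty$ for every $n$ and $j$.
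\item[(ii)] Let $P^\circ_t$ be defined by \eqref{eq:rec} with $m=1$, starting from $P_0^\circ(\xi)=\xi$. The zeros of $P_t^\circ$ form a splitting flow $\pi^\circ_t$ with $J=1$ and $V=0$.
\end{itemize}
\end{prop}
\begin{proof}
See Appendix~\ref{app:approx}.
\end{proof}

We call $\pi_t^\circ$ the {\it reference flow} and write $S^\circ$ for its entropy. In estimates for splitting flows, the positive constants $c,C$ and those implicit in $\asymp$ depend only on $b,\alpha,\beta,C_0,\varrho$. In particular they do not depend on $J$.

\subsection{Entropy representation} The entropy is unchanged by translations of $\pi$, and $-rS'(r)=r^2\operatorname{Var}_r(x)\ge0$. Translating so that $\langle x\rangle_r=0$ and integrating \eqref{eq:S} from $\theta r$ to $r$ gives
\begin{equation}\label{eq:mgf}
\log\big\langle \e^{(1-\theta)r(x-\langle x\rangle_r)}\big\rangle_r=\theta\int_\theta^1\frac{S(rv)-S(r)}{v^2}\,dv,\qquad\theta>0 .
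\end{equation}
If instead $\min\operatorname{supp}\pi=0$, then $r^{-1}\log Z(r)\to0$ as $r\to\infty$, and therefore
\begin{equation}\label{eq:ZfromS}
\log Z(r)=\int_1^\infty\frac{S(rv)}{v^2}\,dv\le S(r).
\end{equation}
For a splitting flow $S$ is continuous on $[0,\infty)^2$, and $S+\log N$ is a Shannon entropy. Hence
\begin{equation}\label{eq:trivial}
-\log N\le S(r,t)\le S(0,t)=\log J .
\end{equation}

\begin{remark}\label{rem:cross}
By \eqref{eq:S}, two entropies satisfy $S\le\tilde S$ if and only if $r^{-1}\log(Z/\tilde Z)$ is nondecreasing. Equivalently, however the two measures are translated, $Z-\tilde Z$ changes sign at most once, and then from negative to positive. This is the analogue of the single-crossing property in \cite{BGGT}, where it is also proved for all relative shifts at once. For the Fisher--KPP equation the device goes back to \cite{KPP}.
\end{remark}

\subsection{The evolution equation} For nonincreasing $C^1$ functions $f,g$ on $(0,1]$ that vanish at $1$, set
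\begin{equation}\label{eq:B}
B(f,g):=\iint_{\theta+\theta'>1}f'(\theta)g'(\theta')\,d\theta\,d\theta'=\int_0^1f(1-\theta)\,|g'(\theta)|\,d\theta .
\end{equation}
The first expression shows that $B$ is symmetric. The second then shows that it is increasing in each argument. For a continuous nonincreasing function $\Delta$ on $(0,1]$ with $\Delta(1)=0$, define
\[
Y_\Delta(\theta):=\exp\Big(\theta\int_\theta^1\frac{\Delta(v)}{v^2}\,dv\Big)-1,\qquad I(\Delta):=B(Y_\Delta,Y_\Delta).
\]
The exponent has derivative at most $-\Delta(\theta)$, so $Y_\Delta$ is nonincreasing, as \eqref{eq:B} requires.

\begin{lm}[Properties of $I$]\label{lm:I}
\begin{itemize}
\item[(i)] If $\Delta_1\le\Delta_2$, then $I(\Delta_1)\le I(\Delta_2)$.
\item[(ii)] If $\Delta(v)=a\log(1/v)$ with $0\le a<2$, then $1-I(\Delta)=2\e^{-a}\,\Gamma(2-a)^2/\Gamma(3-2a)$. This is positive for $a<3/2$ and zero for $a=3/2$.
\item[(iii)] There is $c_1>0$ such that, for $\eta\ge0$, the bound $\Delta(v)\le\frac32\log(1/v)-\eta(1-v)$ implies $1-I(\Delta)\ge c_1\eta$.
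\item[(iv)] Let $0<\gamma<1/2$ and $K,\eta\ge0$. Suppose that $\Delta_i(v)\le\frac32\log(1/v)+K(1-v)$ for $i=1,2$, and that $\Delta_1(v)\le\Delta_2(v)+\eta(v^{-\gamma}-1)$. Then $I(\Delta_i)\le C$ and $I(\Delta_1)\le I(\Delta_2)+C\eta$, with $C=C(K,\gamma)$.
\end{itemize}
\end{lm}
\begin{proof}
See Appendix~\ref{app:I}.
\end{proof}

For a continuous nonincreasing function $W$ of $r$, we write $\Delta_r[W](v):=W(rv)-W(r)$ and
\[
\F[W](r):=\frac{Dr^2}{2}\Big(1-N\e^{W(r)}\big(1-I(\Delta_r[W])\big)\Big).
\]
All time derivatives below are taken from the left.

\begin{prop}[Equation for the entropy]\label{prop:eq}
The entropy of a splitting flow satisfies
\begin{equation}\label{eq:main}
\partial_tS=\F[S]+\Err,\qquad 0\le\Err\le\delta(t)\,(-r\partial_rS),\qquad r,t>0 .
\end{equation}
\end{prop}
\begin{proof}
We have $(\e^{-rx_k}-\e^{-rx_j})/(x_j-x_k)=\int_0^r\e^{-ux_j-(r-u)x_k}du$. Symmetrising the sum in \eqref{eq:ode}, and adding and subtracting the terms with $j=k$, we obtain
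\[
\partial_tZ=\tfrac12D\big(Nr\,Z*Z-r^2Z\big)-rZ\,\langle V\rangle_r,\qquad (Z*Z)(r):=\int_0^rZ(u)Z(r-u)\,du .
\]
By \eqref{eq:S}, this gives
\[
\partial_tS=\frac{Dr^2}2\Big(1-N\Big(\frac{Z*Z}{Z}\Big)'\Big)-r^2\operatorname{Cov}_r(V,x).
\]
The last term is $\Err$. It lies between $0$ and $\delta r^2\operatorname{Var}_r(x)$ because $-\delta\le V'\le0$.

The ratio $(Z*Z)/Z$ is unchanged by translations, so for a given $r$ we may assume that $Z'(r)=0$. Then $Z(r)=\e^{S(r)}$, and \eqref{eq:mgf} says that $Z(\theta r)=Z(r)(1+Y_\Delta(\theta))$ with $\Delta=\Delta_r[S]$. Hence
\begin{align*}
(Z*Z)'(r)&=Z(r)Z(0)+\int_0^rZ(u)Z'(r-u)\,du\\
&=Z(r)^2+\int_0^r\big(Z(u)-Z(r)\big)Z'(r-u)\,du=Z(r)^2\big(1-I(\Delta)\big).
\end{align*}
Dividing by $Z(r)$ completes the proof.
\end{proof}

Since $\F[W](r)$ depends only on the values of $W$ on $(0,r]$, comparison arguments need no condition at $r=\infty$.

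\begin{lm}[First contact]\label{lm:contact}
Let $S$ be the entropy of a splitting flow. Let $W$ be continuous on $(0,\infty)\times[t_0,\infty)$, nonincreasing in $r$ and left differentiable in $t$. Suppose that $S<W$ at time $t_0$, and also for all sufficiently small $r$, uniformly on bounded time intervals. Then either $S<W$ everywhere, or there is a {\rm contact point} $(r,t)$, with $t>t_0$, at which
\[
S=W,\qquad \partial_tW\le\partial_tS,\qquad \Delta_r[S]\le\Delta_r[W],\qquad \F[S]\le\F[W].
\]
The same holds with all the inequalities comparing $S$ and $W$ reversed.
\end{lm}
\begin{proof}
Suppose that $S\ge W$ at $(r_1,t_1)$. By compactness there is an earliest time $t\in(t_0,t_1]$ at which $S(r,t)=W(r,t)$ for some $r\in(0,r_1]$. Then $S\le W$ on $(0,r]\times[t_0,t]$. This gives the first two inequalities, and the third follows from Lemma~\ref{lm:I}(i).
\end{proof}

\section{The edge exponent}\label{sec:edge}

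Define
\[
\Phi(r):=\begin{cases}r^{-2/\alpha},&\alpha>4/3\quad(d<6),\\ r^{-3/2}\,(\log(\e+r))^{1/4},&\alpha=4/3\quad(d=6),\\ r^{-3/2},&\alpha<4/3\quad(d>6).\end{cases}
\]
In each case $r^{3/2}\Phi(r)$ is nondecreasing.

\begin{thm}\label{thm:edge}
Assume {\rm(H1)} and {\rm(H2)}. Then, uniformly in $n\ge0$ and $0<\varepsilon\le1$,
\begin{equation}\label{eq:finite}
\mu_n\big([x_{n,1},x_{n,1}+\varepsilon]\big)\asymp\Phi(1/\varepsilon)+b^{-n}.
\end{equation}
Moreover $x_{n,1}\to x_c\in(0,\infty)$, and
\begin{equation}\label{eq:infinite}
\mu\big([x_c,x_c+\varepsilon]\big)\asymp\Phi(1/\varepsilon).
\end{equation}
\end{thm}

\begin{remark}
The ordinary critical point of the model has been studied rigorously since the work of Bleher and Sinai \cite{BS}; see \cite{Bleher} for a review. Lee--Yang zeros were used for that purpose by Kozitsky \cite{Kozitsky}, who treated vector spins, and by Hara, Hattori and Watanabe \cite{HHW}. Their limiting distribution in the hierarchical spherical model was studied in \cite{MCG}. For the Curie--Weiss model, Kabluchko \cite{Kabluchko} obtained the limiting distribution from the backward heat flow. The zeros on the diamond hierarchical lattice, which is a different model with a finite-dimensional renormalisation map, are analysed in \cite{BLR}. We know of no earlier rigorous determination of the edge exponent of Dyson's model, for any value of $\alpha$.
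\end{remark}

\subsection{Outline of proof of Theorem~\ref{thm:edge}} We show that every splitting flow satisfies $\e^{S(r,t)}\asymp\Phi(r)+b^{-t}$ for $r\ge1$. The argument has three parts.
\begin{enumerate}
\item Lemma~\ref{lm:upper} shows that a large multiple of the claimed answer, slightly modified, is a supersolution of \eqref{eq:main}.
\item Lemma~\ref{lm:lower} constructs subsolutions from truncated square-root edges. At $d=6$ their amplitude grows like $t^{1/4}$.
\item Corollary~\ref{cor:reg} bounds the increments of $S$. These bounds let us pass from entropies to numbers of zeros.
\end{enumerate}

\subsection{Preliminary estimates} In this subsection $S$ is the entropy of a splitting flow.

\begin{lm}\label{lm:upper}
For all $t\ge0$ we have $\e^{S(r,t)}\le C(\Phi(r)+b^{-t})$ if $r\ge1$, and $\e^{S(r,t)}\le Cr^{-3/2}$ if $r\le1$.
\end{lm}
\begin{proof}
We compare $S$ with $W=\log\Psi+2\int_0^t\delta$, where $\Psi$ is specified below in terms of large constants $A\ge K>\e^{C_0}$. In each case $\Psi$ is nonincreasing in $r$ and $r^{3/2}\Psi$ is nondecreasing. Also $\Psi\ge Kb^{-t}$, and $\Psi\ge Ar^{-\varrho}$ for $r\le1$. Hence $S<W$ at time $0$ and, by \eqref{eq:trivial}, for small $r$.

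At a contact point we have $\Delta_r[S]\le\Delta_r[W]\le\frac32\log(1/v)$. It follows that $-r\partial_rS\le\frac32$ and that $I:=I(\Delta_r[W])\le1$. By Lemma~\ref{lm:contact} and \eqref{eq:main},
\[
\partial_t\log\Psi+2\delta\le\tfrac12Dr^2\big(1-N\Psi(1-I)\big)+\tfrac32\delta .
\]
To exclude a contact point it therefore suffices to check that
\begin{equation}\label{eq:super}
-\partial_t\log\Psi\le\tfrac12Dr^2\big(N\Psi(1-I)-1\big).
\end{equation}
The lemma will then follow, since $\int_0^\inf\delta$ is finite.

\smallskip
\noindent\textbf{Case 1: $\alpha>4/3$.} Increasing $\varrho$ if necessary, we may assume that $p\le\varrho<3/2$. Take
\[
\Psi:=\max\{Ar^{-\varrho},\,Ar^{-p},\,Kb^{-t}\}.
\]
By Lemma~\ref{lm:I}(i) and (ii), $1-I\ge c$. Since $N\Psi\ge K$, we can fix $K$ so that the right side of \eqref{eq:super} is at least $Dr^2/2$. The left side vanishes unless $Kb^{-t}\ge Ar^{-p}$. In that case it is at most $\log b$, while $Dr^2\ge\beta(A/(bK))^\alpha$. So \eqref{eq:super} holds for large $A$.

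\smallskip
\noindent\textbf{Case 2: $\alpha\le4/3$.} Take $\Psi:=Ar^{-3/2}\ell(r)+Kb^{-t}$, where
\[
\ell(r):=(\log(\e+r))^{1/4}\ \text{ if }\alpha=4/3,\qquad \ell(r):=2-(1+r)^{-(2-3\alpha/2)}\ \text{ if }\alpha<4/3 .
\]
Let $\zeta:=r\ell'(r)/\ell(r)$ and $\omega:=Kb^{-t}/\Psi$. The function $\ell$ is increasing and concave, so $0<\zeta\le1$ and $\ell(rv)\le\ell(r)(1-\zeta(1-v))$. Using $v^{3/2}\le v$, we get
\[
\frac{\Psi(rv,t)}{\Psi(r,t)}\le v^{-3/2}\big(1-\eta(1-v)\big),\qquad \eta:=(1-\omega)\zeta+\omega .
\]
Put $X:=NAr^{-3/2}\ell(r)$. Lemma~\ref{lm:I}(iii) gives $N\Psi(1-I)\ge c_1N\Psi\eta\ge c_1(X\zeta+K)$. Fix $K\ge2/c_1$. The right side of \eqref{eq:super} is then at least $\frac12Dr^2(1+c_1X\zeta)$, and hence at least $cDr^2(X\zeta)^\vartheta$ for every $\vartheta\in[0,1]$. The left side is $\omega\log b\le bK(\log b)/X$. So we need $Dr^2X(X\zeta)^\vartheta$ to be large for some $\vartheta$.

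For $r\ge1$ we take $\vartheta=\alpha-1$, and this quantity is
\[
\beta A^\alpha r^{2-3\alpha/2}\,\ell^\alpha\,\zeta^{\alpha-1}\ge cA^\alpha .
\]
Here we used $\zeta\ge c\ell^{-4}$ if $\alpha=4/3$, and $\zeta\ge cr^{-(2-3\alpha/2)}$ if $\alpha<4/3$. For $r\le1$ we take $\vartheta=1$. Since $\zeta\ge cr$, the quantity is $\beta N^{2-\alpha}A^2r^{-1}\ell^2\zeta\ge cA^2$. Thus \eqref{eq:super} holds for large $A$.
\end{proof}

\begin{lm}\label{lm:lower}
For all $t\ge0$ and $r\ge1$ we have $\e^{S(r,t)}\ge c(\Phi(r)+b^{-t})$.
\end{lm}
\begin{proof}
By \eqref{eq:trivial}, it suffices to prove that $\e^S\ge c\Phi$. Fix $\gamma\in[1/4,1/2)$ with $q:=4/(3+2\gamma)<\alpha$, taking $\gamma=1/4$ if $\alpha=4/3$. Set
\[
W_{A,R}(r):=\log A-\frac3{2\gamma}\log(R^\gamma+r^\gamma),\qquad \omega:=\frac{R^\gamma}{R^\gamma+r^\gamma}.
\]
Then
\[
0\le\tfrac32\log(1/v)-\Delta_r[W_{A,R}](v)=\frac3{2\gamma}\log\big(1+\omega(v^{-\gamma}-1)\big)\le\frac{3\omega}{2\gamma}(v^{-\gamma}-1).
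\]
Lemma~\ref{lm:I}(ii) and (iv) give $1-I(\Delta_r[W_{A,R}])\le C\omega$. We also have $r^2\omega\,\e^{W_{A,R}}\le AR^\gamma r^{1/2-\gamma}$, so Young's inequality yields
\[
\F[W_{A,R}]\ge\tfrac14Dr^2-C_1D\,(NAR^\gamma)^q .
\]
Now let $A$ and $R$ depend on time, with $AR^{-3/2}$ nonincreasing, and suppose that
\begin{equation}\label{eq:sub}
\frac{\dot A}A+C_1D\,(NAR^\gamma)^q<\frac32\,\omega\,\frac{\dot R}R+\frac{Dr^2}4\qquad\text{for all }r>0 .
\end{equation}
Then $\partial_tW_{A,R}<\F[W_{A,R}]$. Since $\Err\ge0$ and $S(0,t)$ is constant, Lemma~\ref{lm:contact} shows that the inequality $S>W_{A,R}$ on $[0,\infty)$ is preserved in time.

As a first application, suppose that
\begin{equation}\label{eq:freezehyp}
S(\cdot,t_0)>W_{A_0,R}\ \text{ on }[0,\infty),\qquad b^{-\alpha t_0}(b^{t_0}A_0R^\gamma)^q\le1 .
\end{equation}
Keep $R$ fixed, and solve $\dot A/A=-C_1D(NA_0R^\gamma)^q$ with $A(t_0)=A_0$. Then \eqref{eq:sub} holds, and $A(t)\ge cA_0$ because $q<\alpha$. Thus \eqref{eq:freezehyp} implies
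\begin{equation}\label{eq:freeze}
\e^{S(r,t)}\ge cA_0r^{-3/2},\qquad r\ge R,\quad t\ge t_0 .
\end{equation}

\smallskip
\noindent\textbf{Case 1: $\alpha<4/3$.} By \eqref{eq:trivial}, we may take $t_0=0$, $R=1$ and $A_0=1/2$.

\smallskip
\noindent\textbf{Case 2: $\alpha>4/3$.} For an integer $t_0\ge0$, condition \eqref{eq:freezehyp} holds with $R=b^{\alpha t_0/2}$ and $A_0=\frac12b^{-t_0}R^{3/2}$, again by \eqref{eq:trivial}. Hence $\e^{S(R,t)}\ge cb^{-t_0}=cR^{-p}$ for $t\ge t_0$. For $t\le t_0$ the same bound follows from \eqref{eq:trivial}. Monotonicity in $r$ extends it to all $r\ge1$.

\smallskip
\noindent\textbf{Case 3: $\alpha=4/3$.} Here $q=8/7$. For small $a\in(0,1)$ and large $T$, put
\[
w:=\frac{T}{t+T},\qquad A:=aw^{-1/4},\qquad R:=b^{2t/3}w^{9/2}.
\]
Then $\dot A/A=w/(4T)$ and $\dot R/R\ge\frac13\log b$, so $AR^{-3/2}$ decreases. Also
\begin{equation}\label{eq:w}
b^{-4t/3}(b^tAR^{1/4})^{8/7}=a^{8/7}w\le1 .
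\end{equation}
The left side of \eqref{eq:sub} is therefore at most $(1/(4T)+Ca^{8/7})w$. If $r\le Rw^{-4}$ then $\omega\ge w/2$, and otherwise $Dr^2\ge cw$. So the right side is at least $cw$, with $c$ independent of $a$ and $T$, and we can fix $a$ and $T$ so that \eqref{eq:sub} holds. At time $0$ we have $W_{A,R}<0\le S$, and hence $S>W_{A,R}$ at all times.

By \eqref{eq:w}, condition \eqref{eq:freezehyp} now holds at every $t_0$. Given $r\ge1$, choose $t_0$ with $b^{t_0}=r$. Then $R(t_0)\le r$ and $A(t_0)\ge c(\log(\e+r))^{1/4}$, so \eqref{eq:freeze} gives the result for $t\ge t_0$. For $t\le t_0$, \eqref{eq:trivial} gives $\e^S\ge c/r\ge c\Phi(r)$.
\end{proof}

\begin{cor}\label{cor:reg}
For all $t\ge0$ and $v\in(0,1]$,
\begin{align}
\Delta_r[S](v)&\le\tfrac32\log(1/v)+C,\qquad -r\partial_rS\le C,&&r\ge1,\label{eq:reg1}\\
\Delta_r[S](v)&\le\tfrac32\log(1/v)+C(1-v),&&r\ge2.\label{eq:reg2}
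\end{align}
\end{cor}
\begin{proof}
The first bound follows from Lemmas~\ref{lm:upper} and~\ref{lm:lower}, since $r^{3/2}\Phi(r)$ is nondecreasing. It shows that the right side of \eqref{eq:mgf} is bounded at $\theta=1/2$ and $\theta=3/2$. Hence $-r\partial_rS=r^2\operatorname{Var}_r(x)\le8\langle\cosh(r(x-\langle x\rangle_r)/2)\rangle_r\le C$. To obtain \eqref{eq:reg2}, use the first bound for $v\le1/2$ and the second for $v\ge1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:edge}} Let $S_n$ be the entropy of $\mu_n$. We use the following standard fact. If measures on $[0,\infty)$ converge vaguely to a nonzero limit, and their Laplace transforms are bounded at each $r>0$, then the transforms and their derivatives converge, and so do the entropies.

\subsubsection{Proof of \eqref{eq:finite}} Translate the measures $\pi_n$ of Proposition~\ref{prop:approx}(i) so that their first points lie at $0$. Their Laplace transforms are bounded uniformly in $J$, by \eqref{eq:ZfromS} and Lemma~\ref{lm:upper}. Therefore
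\begin{equation}\label{eq:Jlimit}
S(r,n)\to S_n(r)\quad\text{as }J\to\infty .
\end{equation}
In particular $S_n$ satisfies Lemmas~\ref{lm:upper} and~\ref{lm:lower} and the first bound in \eqref{eq:reg1}.

Translate $\mu_n$ so that $x_{n,1}=0$. Then $\mu_n([0,1/r])\le\e Z(r)\le\e^{1+S_n(r)}$. For $L\ge1$ and $\varepsilon\le1$ this gives
\begin{equation}\label{eq:count}
\mu_n\big([x_{n,1},x_{n,1}+L\varepsilon]\big)\le CL^{3/2}\big(\Phi(1/\varepsilon)+b^{-n}\big).
\end{equation}
For the lower bound, \eqref{eq:ZfromS} and \eqref{eq:reg1} give a constant $C_2\ge1$ such that
\[
r\langle x\rangle_r=S_n(r)-\log Z(r)=\int_1^\infty\frac{S_n(r)-S_n(rv)}{v^2}\,dv\le C_2,\qquad r\ge1 .
\]
Take $r=2C_2/\varepsilon$. By Markov's inequality, $\mu_n([0,\varepsilon])\ge\frac12Z(r)\ge c\,\e^{S_n(r)}$. Lemma~\ref{lm:lower} completes the proof of \eqref{eq:finite}.

\subsubsection{Proof of \eqref{eq:infinite}} If $x_{n,1}\to\infty$ along a subsequence, then \eqref{eq:count} gives $\int x^{-2}d\mu_n\to0$, contrary to Proposition~\ref{prop:basic}(iii). So the sequence $(x_{n,1})$ is bounded. Let $x>0$ be one of its limit points. Then $\mu$ has no mass below $x$, and \eqref{eq:finite} and \eqref{eq:count} give $\mu([x,x+\varepsilon])\asymp\Phi(1/\varepsilon)$. Hence $x=x_c$, which proves the theorem. By the fact above, $S_n$ also converges pointwise to the entropy $S_\infty$ of $\mu$. \qed

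\section{Convergence to the limiting configuration}\label{sec:conv}

Throughout this section $\alpha>4/3$, that is $d<6$.

\begin{defn}[Frame fixing]
We pin the first zero at the origin and measure distances in units of $\sqrt{D_n}$. The counting measure of the points $(x_{n,j}-x_{n,1})/\sqrt{D_n}$, and its counterpart for the reference flow, have the entropies
\[
u_n(s):=n\log b+S_n\big(s/\sqrt{D_n}\big),\qquad u_n^\circ(s):=n\log b+S^\circ\big(s/\sqrt{D_n},n\big).
\]
By scaling, $u_n^\circ$ does not depend on $\beta$.
\end{defn}

\begin{thm}\label{thm:conv}
Let $\alpha>4/3$. There are a function $u$, a sequence $0=z_1\le z_2\le\cdots$ with $1+z_j\asymp j^{\alpha/2}$, and a nonzero Radon measure $\mu_*$ on $[0,\infty)$, all depending only on $b$ and $\alpha$, with the following property. For every $m$, $\nu$ and $\beta$ satisfying {\rm(H1)} and {\rm(H2)} there are $C,\lambda>0$ such that
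\begin{align}
&|u_n(s)-u(s)|\le C\e^{-\lambda n}(1+s^{-1/4}),&&s>0,\ n\ge C,\label{eq:c1}\\
&\lim_{n\to\infty}\frac{x_{n,j}-x_{n,1}}{\sqrt{D_n}}=z_j,&&j\ge1,\label{eq:c2}\\
&\lim_{n\to\infty}b^n\mu\big(x_c+\sqrt{D_n}\;\cdot\;\big)=\mu_*&&\text{vaguely}.\label{eq:c3}
\end{align}
\end{thm}

\begin{remark}
No scale factor has to be fitted in \eqref{eq:c2} or \eqref{eq:c3}. The temperature enters only through $\sqrt{D_n}=\sqrt\beta\,b^{-\alpha n/2}$, and the spin law does not enter at all. So the amplitude of the singularity is universal, as well as its exponent. By \eqref{eq:c3}, the limit has the discrete scale invariance $\mu_*(b^{\alpha/2}E)=b\,\mu_*(E)$.
\end{remark}

\subsection{Outline of proof of Theorem~\ref{thm:conv}} There are two preliminary results.
\begin{enumerate}
\item A single zero has the least possible entropy, and plays the role of the step initial condition in \cite{BGGT}. Lemma~\ref{lm:mono} shows that the reference flow stays below every other flow. Comparing it with its own time shift shows that $u_n^\circ$ increases with $n$.
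\item Lemma~\ref{lm:attract} shows that every other flow approaches the reference flow. The proof uses a supersolution whose parameters relax exponentially, an idea due to Fife and McLeod \cite{FM}.
\end{enumerate}
Both results use the functions
\[
S^k(r,t):=\log k+S^\circ(\sqrt k\,r,t),\qquad k>0 .
\]
This rescaling is a symmetry of the nonlinear term in $\F$, but not of the term $Dr^2/2$. From \eqref{eq:main} with $\Err=0$ we get
\begin{equation}\label{eq:Sk}
\partial_tS^k=\F[S^k]+\tfrac12(k-1)Dr^2 .
\end{equation}

\subsection{Preliminary estimates}

\begin{lm}\label{lm:mono}
Every splitting flow satisfies $S\ge S^\circ$. Moreover $u^\circ_{n+1}\ge u_n^\circ$ for all $n$, and $u:=\lim_nu_n^\circ$ is finite.
\end{lm}
\begin{proof}
Let $k<1$. By \eqref{eq:trivial}, $S\ge0>\log k=S^k$ when $t=0$ and when $r=0$. At a contact point we would have $\partial_tS^k\ge\partial_tS\ge\F[S]\ge\F[S^k]$, which contradicts \eqref{eq:Sk}. Thus $S>S^k$, and we let $k\uparrow1$.

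The zeros of $P^\circ_{t+1}$, multiplied by $b^{\alpha/2}$, form a splitting flow with $J=b$ and $V=0$. Its entropy is
\begin{equation}\label{eq:shift}
\tilde S(r,t)=\log b+S^\circ(b^{\alpha/2}r,t+1).
\end{equation}
At $t=n$, the inequality $\tilde S\ge S^\circ$ reads $u^\circ_{n+1}\ge u_n^\circ$. Finally, Lemma~\ref{lm:upper} and the bound $S^\circ\le0$ give
\begin{equation}\label{eq:ubound}
\exp u_n^\circ(s)\le C(1+s^{-p}),
\end{equation}
so the limit is finite.
\end{proof}

\begin{lm}\label{lm:attract}
There are constants $\lambda,t_0>0$ such that every splitting flow satisfies
\[
S(r,t)-S^\circ(r,t)\le C\e^{-\lambda t}(1+s^{-1/4}),\qquad s:=rb^{-\alpha t/2},\quad r>0,\quad t\ge t_0 .
\]
\end{lm}
\begin{proof}
We choose $\kappa_0$, $a$, $\lambda$ and $t_0$, in that order, and set
\[
\kappa(t):=\kappa_0\e^{-\lambda(t-t_0)},\qquad k:=1+\kappa,\qquad \eta(r,t):=a\kappa s^{-1/4},\qquad W:=S^{k}+\eta .
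\]
We require $\lambda\le\min\{\alpha/16,\alpha-1\}\log b$. This ensures that $\partial_t\eta\ge\frac{\alpha}{16}(\log b)\,\eta$ and that $\delta/\kappa$ is nonincreasing. Since $S^k\le S^\circ+\kappa$, it suffices to prove that $S<W$ for $t\ge t_0$.

For $r\ge1$, Lemmas~\ref{lm:upper} and~\ref{lm:lower} give $S-S^k\le C-(1-p/2)\log k$. We fix $\kappa_0$ so that this is negative when $k=1+\kappa_0$. For $r\le2$ and $t\ge t_0$ the same lemmas give $S-S^k\le C+\frac32\log^+(1/r)$, whereas $\eta\ge a\kappa_0b^{\alpha t_0/8}r^{-1/4}$. If $t_0$ is large in terms of $a$, we therefore have $S<W$ at time $t_0$, and also whenever $r\le2$.

Suppose that $(r,t)$ is a contact point, so that $r>2$. Let $I=I(\Delta_r[S])$ and $I^k=I(\Delta_r[S^k])$. We have $\Delta_r[S]\le\Delta_r[S^k]+\eta(v^{-1/4}-1)$. By \eqref{eq:reg2} and Lemma~\ref{lm:I}(iv), it follows that $I-I^k\le C\eta$ and $I^k\le C$. Also $Dr^2\asymp s^2$, and $N\e^S\le C(1+s^{-p})$ by Lemma~\ref{lm:upper}. As $S=S^k+\eta$ at the contact point,
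\[
\F[S]-\F[S^k]=\tfrac12Dr^2N\e^S\Big(I-I^k+(\e^{-\eta}-1)(1-I^k)\Big)\le C(s^2+s^{2-p})\eta .
\]
By \eqref{eq:main} and \eqref{eq:reg1}, we conclude that
\[
\partial_tS\le\F[S^k]+C(s^2+s^{2-p})\eta+C\delta .
\]
On the other hand $\partial_kS^k\le1$ and $\dot k=-\lambda\kappa$, so \eqref{eq:Sk} gives
\[
\partial_tW\ge\F[S^k]+c\kappa s^2+c\eta-\lambda\kappa .
\]
Dividing the inequality $\partial_tW\le\partial_tS$ by $\kappa$, we obtain
\begin{equation}\label{eq:contra}
c\,(s^2+as^{-1/4})\le Ca\,(s^2+s^{2-p})s^{-1/4}+\lambda+C\delta(t_0)/\kappa_0 ,
\end{equation}
where $c$ and $C$ do not depend on $a$, $\lambda$ or $t_0$.

Choose $s_0>0$ with $C(s_0^2+s_0^{2-p})\le c/2$, and then $a\in(0,1]$ with $Ca(1+s_0^{-p})s_0^{-1/4}\le c/2$. Considering $s\le s_0$ and $s\ge s_0$ separately, we see that the first term on the right of \eqref{eq:contra} is at most half of the left side. The other half is at least $ca/2$. Hence \eqref{eq:contra} is false when $\lambda$ is small and $t_0$ is large, and there is no contact point.
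\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}

\subsubsection{Proof of \eqref{eq:c1}} Lemmas~\ref{lm:mono} and~\ref{lm:attract}, together with \eqref{eq:Jlimit}, give $0\le u_n-u_n^\circ\le C\e^{-\lambda n}(1+s^{-1/4})$ for large $n$. Applied to the flow \eqref{eq:shift}, they give the same bound for $u^\circ_{n+1}-u_n^\circ$. Summing the latter bound over $n$ proves \eqref{eq:c1}.

\subsubsection{Proof of \eqref{eq:c2}} By \eqref{eq:ZfromS}, the Laplace transform of the pinned counting measure is $\exp\int_1^\infty u_n(sv)v^{-2}dv$. Since $0\le u_n(sv)\le u_n(s)$, it converges for every $s>0$ to a finite limit determined by $u$. By the continuity theorem the counting measures converge vaguely. The limit is again a counting measure, and has an atom at $0$. By \eqref{eq:finite} it gives mass $\asymp1+z^p$ to $[0,z]$. Listing its atoms with multiplicity as $z_1\le z_2\le\cdots$, we obtain \eqref{eq:c2} and $1+z_j\asymp j^{\alpha/2}$. The same argument applies to the reference flow, with the same limit.

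\subsubsection{Proof of \eqref{eq:c3}} For $r\ge2$, equation \eqref{eq:main}, Corollary~\ref{cor:reg} and Lemmas~\ref{lm:I}(iv) and~\ref{lm:upper} give $|\partial_tS|\le C(Dr^2+(Dr^2)^{1-p/2}+\delta)$. Integrating in time and using \eqref{eq:Jlimit}, we get
\[
|S_\infty(r)-S_l(r)|\le C\big((D_lr^2)^{1-p/2}+b^{(1-\alpha)l}\big)\qquad\text{if }r\ge2,\ D_lr^2\le1 .
\]
The measure on the left of \eqref{eq:c3} has entropy $\hat u_n(s)=n\log b+S_\infty(s/\sqrt{D_n})$. Take $r=s/\sqrt{D_n}$ and $l=n+i$, where $i$ is so large that $s_i:=b^{-\alpha i/2}s\le1$. Then $n\log b+S_l(r)=u_{n+i}(s_i)-i\log b$, and so
\[
\limsup_{n\to\infty}\big|\hat u_n(s)-u(s_i)+i\log b\big|\le Cs_i^{2-p}.
\]
Letting $i\to\infty$ shows that $\hat u_n(s)$ converges to the finite limit $\lim_i(u(s_i)-i\log b)$, which depends only on $b$, $\alpha$ and $s$. By \eqref{eq:reg1} we may apply dominated convergence in \eqref{eq:ZfromS}. The Laplace transforms therefore converge to a positive finite limit, and \eqref{eq:c3} follows. \qed

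\section{Shape of the limiting configuration}\label{sec:shape}

In this section $\g$ and $\g'$ are independent standard Gaussian variables in $\R$.

\subsection{Below six dimensions} For scalar spins, in the units $\sqrt{D_n}$, one step of \eqref{eq:rec} is the renormalisation map
\[
\T f(\xi):=\E\Big[f\big(b^{-\alpha/2}(\xi+i\g)\big)^b\Big].
\]
The limit in Theorem~\ref{thm:conv} is a travelling wave of this map, and thus a fixed point of the induced map on configurations seen from their first point.

\begin{thm}\label{thm:fixed}
Let $\alpha>4/3$, let $y_j:=1+z_j$, and let $f(\xi):=\prod_j(1-\xi/y_j)\e^{\xi/y_j}$. The points $z_j$ are distinct, and there are constants $A\ne0$, $a$ and $\tau$ such that
\[
\T f(\xi)=A\,\e^{a\xi}f(\xi-\tau).
\]
\end{thm}
\begin{proof}
Divide the zeros of $P_n^\circ$ by $\sqrt{D_n}$ and translate them so that the first lies at $1$. Call the resulting points $y_{n,j}$, and let $f_n$ be the corresponding canonical product. Then $y_{n,j}\to y_j$, and $y_{n,j}\ge cj^{\alpha/2}$ by \eqref{eq:ubound}. It follows that $|f_n(\xi)|\le\exp(C|\xi|^{3/2})$, and that $f_n\to f$ and $\T f_n\to\T f$ locally uniformly.

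Translating a function merely translates its image under $\T$. Multiplying it by an exponential merely translates the zeros of that image, because $\E[\e^{ia\g}h(\xi+i\g)]=\e^{-a^2/2}\,\E[h(\xi-a+i\g)]$. Hence the zeros of $\T f_n$ are $y_{n+1,j}+\tau_n$ for some real $\tau_n$. For the same reason, the functions
\[
h_{n,t}(\xi):=\E\big[f_n(b^{-\alpha/2}(\xi+i\sqrt t\,\g))^b\big],\qquad 0\le t\le1,
\]
have only real zeros.

We claim that $(\tau_n)$ is bounded. Let $G=-h_{n,t}'/h_{n,t}$, which vanishes at $\xi=t=0$. As long as all the zeros are positive, at $\xi=0$ we have $\partial_tG=GG'-\frac12G''\le GG'$, and so $G\le0$ there. If the first zero reached the origin, $G$ would tend to $+\infty$. Thus $\tau_n\ge-1$. Next, $\E[\T f(\xi+\g')]=f(b^{-\alpha/2}\xi)^b$ by the mean value property, so $\T f$ is not a multiple of an exponential. Since its order is less than $2$, it has a zero, and Hurwitz's theorem bounds $\tau_n$ from above.

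Along a subsequence $\tau_n\to\tau$, and so the zeros of $\T f$ are the points $y_j+\tau$. Hadamard's theorem gives the stated identity.

Finally, suppose that $\T f$ has a zero $x$ of order $k\ge2$. As $\varepsilon\to0$, the function $\varepsilon^{-k}\,\E[\T f(x+\varepsilon y+\varepsilon\g')]$ converges to a nonzero multiple of $\E(y+\g')^k$, which has nonreal zeros. But $\E[\T f(\cdot+\varepsilon\g')]=\lim_nh_{n,1-\varepsilon^2}$ has only real zeros. This contradicts Hurwitz's theorem.
\end{proof}

\subsection{At and above six dimensions} When $d\ge6$, the last step of the recursion moves the zeros through many spacings. The shape of the edge then follows from Theorem~\ref{thm:edge} by the classical analysis of a cubic saddle point. Let $0<\mathsf a_1<\mathsf a_2<\cdots$ be the zeros of $\operatorname{Ai}(-u)$.

\begin{thm}\label{thm:airy}
Let $m=1$ and $1<\alpha\le4/3$, and assume {\rm(H1)} and {\rm(H2)}. There is a sequence $\ell_n$ such that
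\[
\lim_{n\to\infty}\frac{x_{n,j}-x_{n,1}}{\ell_n}=\mathsf a_j-\mathsf a_1,\qquad j\ge1 .
\]
It satisfies $\ell_n\asymp b^{-2n/3}$ if $\alpha<4/3$, and $\ell_n\asymp b^{-2n/3}n^{-1/6}$ if $\alpha=4/3$.
\end{thm}
\begin{proof}
Write $D=D_n$, $N=b^n$ and $h=\Xi_{n-1}^b$. For small $\varepsilon>0$, set
\[
w:=x_{n-1,1}-\varepsilon,\qquad M:=1+N\Phi(1/\varepsilon),\qquad \Sigma_k:=\sum_x(x-w)^{-k},
\]
where $x$ runs over all the zeros of $h$, with multiplicity. For $k=2,3,4$, the positive zeros contribute $\asymp M\varepsilon^{-k}$ to $\Sigma_k$, by \eqref{eq:finite} and \eqref{eq:count}. The negative zeros contribute $O(N)$, by (H2).

Since $DN\to0$, we can choose $\varepsilon=\varepsilon_n\to0$ so that $D\Sigma_2=1$. Then $M\asymp\varepsilon^2/D$ and $N\varepsilon^2=o(M)$. Moreover $M\to\infty$. Otherwise $\varepsilon\asymp N^{-\alpha/2}$ along a subsequence on which $M$ is bounded, whereas $N\Phi(N^{\alpha/2})\to\infty$. Put $\rho:=\Sigma_3^{-1/3}\asymp\varepsilon M^{-1/3}$ and $\ell_n:=D/\rho\asymp\varepsilon M^{-2/3}$. The relation $M\asymp N\Phi(1/\varepsilon)\asymp\varepsilon^2/D$ shows that $\log(1/\varepsilon)\asymp n$, and gives the stated order of $\ell_n$.

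Let $G=-h'/h$ and $\xi_n:=w-DG(w)$. The function $G$ is strictly convex on $[0,w]$, with $G(0)=0$ and $G'(w)=1/D$. Hence $\xi_n>0$, and Lemma~\ref{lm:barrier} shows that $x_{n,1}>\xi_n$.

With $E(v):=(1-v)\e^{v+v^2/2}$, Hadamard's theorem gives
\[
h(w+z)=h(w)\,\e^{-G(w)z-z^2/2D}\prod_xE\big(z/(x-w)\big).
\]
By \eqref{eq:rec}, $\Xi_n(\xi)$ is a constant multiple of $\int_{i\R}h(w+z)\,\e^{(w+z-\xi)^2/2D}dz$. As $h$ has order less than $2$, we may deform the contour to the pair of rays $\mathcal C=\{\arg z=\pm2\pi/3\}$. Up to a factor without zeros, $\Xi_n(\xi_n+\ell_nu)$ is therefore equal to
\begin{equation}\label{eq:airyint}
\int_{\mathcal C}\e^{-u\zeta}\prod_xE\Big(\frac{\rho\zeta}{x-w}\Big)\,d\zeta .
\end{equation}
For fixed $\zeta$ the product is $\exp(-\zeta^3/3+O(\rho^4\Sigma_4))$, and $\rho^4\Sigma_4\asymp M^{-1/3}\to0$.

To dominate the integrand, let $\psi(v):=\min(v^3,v^2)$. For $v\ge0$,
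\[
\log\big|E(v\e^{\pm2\pi i/3})\big|=-\int_0^v\frac{t^2(1+t/2)}{1+t+t^2}\,dt\le-c\,\psi(v).
\]
At least $cM$ positive zeros lie within $2\varepsilon$ of $w$. So the positive zeros contribute at most $-cM\psi(\rho|\zeta|/\varepsilon)$ to the logarithm of the modulus of the product. Since $\log|E(v)|\le C\psi(|v|)$ on $\C$, the negative zeros contribute at most $CN\psi(\rho|\zeta|)\le CN\varepsilon^2\psi(\rho|\zeta|/\varepsilon)$, which is negligible in comparison. The product is thus bounded by $\e^{-c\psi(|\zeta|)}$ for large $n$.

Hence \eqref{eq:airyint} converges, locally uniformly in $u$, to $\int_{\mathcal C}\e^{-u\zeta-\zeta^3/3}d\zeta$, which is a nonzero multiple of $\operatorname{Ai}(-u)$. Since $x_{n,1}>\xi_n>0$, Hurwitz's theorem gives $(x_{n,j}-\xi_n)/\ell_n\to\mathsf a_j$.
\end{proof}

\appendix

\section{Proofs}

\subsection{Two lemmas on the backward heat flow} For $m=1$ the first lemma is classical \cite{deBruijn,CSV}. The second is a form of the barrier method of \cite{MSS}.

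\begin{lm}\label{lm:split}
Let $P_t$, $t_0\le t\le t_1$, be real polynomials solving \eqref{eq:heat} with constant $D$, and suppose that $P_{t_0}$ has only real zeros. If $m>1$, suppose also that each $P_t$ is even with $P_t(0)\ne0$. Then the zeros of $P_t$ are real and simple for $t_0<t\le t_1$.
\end{lm}
\begin{proof}
The leading term of $P_t$ is constant, so the zeros move continuously. Let $x$ be a real zero of $P_t$ of order $k$. Expanding the finite sum $\e^{\mp\varepsilon^2\Lap/2}P_t$ near $x$, we see that as $\varepsilon\to0$,
\[
\varepsilon^{-k}P_{t\pm\varepsilon^2/D}(x+\varepsilon y)\to\frac{P_t^{(k)}(x)}{k!}\,\e^{\mp\partial_y^2/2}y^k .
\]
With the upper sign the limit is a multiple of the Hermite polynomial, which has $k$ simple real zeros. So if all the zeros are real at some time, they remain real for a short time afterwards. Reality is a closed condition, and hence it holds on $[t_0,t_1]$. With the lower sign the limit has nonreal zeros if $k\ge2$. This rules out multiple zeros for $t>t_0$.
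\end{proof}

\begin{lm}\label{lm:barrier}
Let $h_t$ be an even entire solution of \eqref{eq:heat} with constant $D$, of order less than $2$ and with only real zeros, and let $G=-h_t'/h_t$. Suppose that $h_{t_0}$ has no zero in $[0,\xi_0]$ and that $G(\xi_0,t_0)\le G_0$. Put $\xi(t)=\xi_0-DG_0(t-t_0)$. As long as $\xi(t)>0$, the function $h_t$ has no zero in $[0,\xi(t)]$, and $G(\xi(t),t)\le G_0$.
\end{lm}
\begin{proof}
In terms of the positive zeros, $G=\sum_j2\xi/(x_j^2-\xi^2)$. So $G$ is convex and $G/\xi$ is increasing on $(0,x_1)$, and on that interval
\[
\partial_tG=D\Big(GG'-\tfrac12G''-\tfrac{m-1}2(G/\xi)'\Big)\le DGG' .
\]
Along $\xi(t)$ this gives $\frac d{dt}(G-G_0)\le DG'\,(G-G_0)$. Hence $G\le G_0$ for as long as $\xi(t)<x_1(t)$. The first zero cannot reach $\xi(t)$, because $G(\xi(t),t)$ would then tend to $+\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}\label{app:approx}

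A simple zero of a polynomial solution $P$ of \eqref{eq:heat} moves with velocity $\frac12D\,\Lap P/P'$. Part (ii) thus follows from Lemma~\ref{lm:split}. We turn to part (i).

\subsubsection{Approximation by polynomials} Let $\varrho_0:=\varkappa/(\varkappa-1)<3/2$. By (H1) and Young's inequality, $|\Xi_0(\xi)|\le C\exp|\xi|^{\varrho_0}$. Hence $\Xi_0(\xi)=\prod_j(1-\xi^2/x_{0,j}^2)$, and $\#\{j:x_{0,j}\le x\}\le Cx^{\varrho_0}$. The product is infinite, since $\Xi_0$ is nonconstant and bounded on $\R$.

Let $P_0$ be the product of the first $J$ factors, and define $P_t$ from it by \eqref{eq:rec}. We have $|P_0(\zeta)|\le\Xi_0(i|\zeta|)\le C\exp|\zeta|^{\varrho_0}$. A bound of the form $C\exp(C|\zeta|^{\varrho_0})$ survives each step of \eqref{eq:rec}, with new constants. By dominated convergence, $P_t\to\Xi_t$ as $J\to\infty$, locally uniformly in $\xi$ and $t$. Since $\Xi_t(0)\ge1$, Lemma~\ref{lm:split} applies on any given bounded time interval once $J$ is large. On such an interval the function $g:=-N^{-1}P_t'/P_t$ has $g'(0,t)$ bounded uniformly in $J$.

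\subsubsection{Uniform gap} Choose $n_0$ with $4\chi\sum_{n>n_0}D_nb^n\le1$. Then choose $\xi_0>0$ so small that $\Xi_{n_0}$ has no zero in $[0,\xi_0]$ and
\[
-b^{-n_0}\,\Xi_{n_0}'(\xi_0)/\Xi_{n_0}(\xi_0)<g_0:=2\chi\xi_0 .
\]
The same holds for $P_{n_0}$ when $J$ is large. The curve $\xi(t)=\xi_0-g_0\int_{n_0}^tDN$ stays above $\xi_0/2$.

Until the first time at which $P_t(0)=0$, the zeros of $P_t$ are real by Lemma~\ref{lm:split}. The function $g$ is continuous at integer times, so we may apply Lemma~\ref{lm:barrier} on successive intervals with $G_0=Ng_0$. It shows that $P_t$ has no zero in $[0,\xi_0/2]$ for $t\ge n_0$. By continuity of the zeros, $P_t(0)$ never vanishes. Moreover
\begin{equation}\label{eq:chiJ}
2N^{-1}\sum_jx_j(t)^{-2}=g'(0,t)\le g(\xi(t),t)/\xi(t)\le4\chi,\qquad t\ge n_0 .
\end{equation}

\subsubsection{Verification of Definition~\ref{def:flow}} The $JN$ positive zeros of $P_t$ satisfy \eqref{eq:ode} with
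\[
V_t(x)=D\sum_k\frac1{x+x_k}+\frac{D(m-1)}{2x}.
\]
For $x\ge x_1$, the bounds on $g'(0,t)$ give $0\le-V_t'(x)\le mD\sum_kx_k^{-2}\le CDN\le Cb^{(1-\alpha)t}$.

Finally, translate $\pi_0$ so that its first point is $0$. Then $1\le Z(r)\le C(1+r^{-\varrho_0})$, uniformly in $J$. For $0<\theta<1$, Jensen's inequality gives
\[
\log Z(\theta r)\ge\log Z(r)+(1-\theta)r\langle x\rangle_r\ge(1-\theta)S(r,0).
\]
We choose $\theta$ so small that $\varrho:=\varrho_0/(1-\theta)<3/2$. \qed

\subsection{Proof of Proposition~\ref{prop:basic}}\label{app:basic}

\subsubsection{Proof of {\rm(i)}} The approximation by polynomials above did not use (H2). It gives the bound on the order, and the zeros are real by Hurwitz's theorem. There are infinitely many of them because $\Xi_t$ is nonconstant and bounded on $\R$.

\subsubsection{Proof of {\rm(ii)}} For real $h$ we have $\Xi_n(ih)\ge\Xi_{n-1}(ih)^b$. Also $-H_n\le C\sum_v|\phi_v|^2$, since $\alpha>1$. Hence $b^{-n}\log\Xi_n(ih)$ increases to a finite limit $F(h)$, and
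\begin{equation}\label{eq:pressure}
\int\log(1+h^2/x^2)\,\mu_n(dx)\to F(h)-F(0).
\end{equation}
If $\inf_nx_{n,1}>0$, this bounds $\chi_n=2\int x^{-2}d\mu_n$. The converse follows from the uniform gap above. If $4\chi_0\sum_{n\ge1}D_nb^n\le1$, then the proof of \eqref{eq:chiJ} applies with $n_0=0$ and with $\chi_0$ in place of $\chi$. So (H2) holds for small $\beta$.

\subsubsection{Proof of {\rm(iii)}} The images of $x^{-2}\mu_n(dx)$ under $y=x^{-2}$ have bounded mass and are supported in a fixed compact interval. By \eqref{eq:pressure}, each of their limit points integrates $y^{-1}\log(1+h^2y)$ to $F(h)-F(0)$. Expanding in $h$ determines all its moments. So the limit point is unique, and $\mu_n$ converges vaguely. Finally, $F(h)\ge\log\Xi_0(ih)\to\infty$ as $h\to\infty$, and the left side of \eqref{eq:pressure} is at most $h^2\int x^{-2}d\mu_n$. This proves the last claim. \qed

\subsection{Proof of Lemma~\ref{lm:I}}\label{app:I}

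Part (i) follows from the monotonicity of $B$.

\subsubsection{Proof of {\rm(ii)}} Here $Y_\Delta=Y_a$, where $Y_a(\theta):=\theta^{-a}\e^{a(\theta-1)}-1$. The integral $-\int_0^1Y_a(1-\theta)Y_a'(\theta)\,d\theta$ is analytic for $\operatorname{Re}a<2$, since $Y_a$ has a double zero at $1$. It therefore suffices to treat $0<a<1$.

In that range take $Z(r)=r^{-a}$, whose entropy is $a-a\log r$. The identity $((Z*Z)/Z)'=\e^S(1-I)$ from the proof of Proposition~\ref{prop:eq} holds for the bounded functions $(r+\varepsilon)^{-a}$. It passes to the limit $\varepsilon\to0$ by dominated convergence. Since $(Z*Z)/Z=r^{1-a}\,\Gamma(1-a)^2/\Gamma(2-2a)$, we get
\[
1-I=\e^{-a}\,\frac{(1-a)\Gamma(1-a)^2}{\Gamma(2-2a)}=2\e^{-a}\,\frac{\Gamma(2-a)^2}{\Gamma(3-2a)} .
\]

\subsubsection{Proof of {\rm(iii)}} The exponential has slope at least $1$ on $[0,\infty)$, so $Y_{3/2}(\theta)-Y_\Delta(\theta)\ge\eta\,\theta\int_\theta^1(1-v)v^{-2}dv$. By (ii) and the monotonicity of $B$,
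\[
1-I(\Delta)\ge B(Y_{3/2},Y_{3/2})-B(Y_\Delta,Y_{3/2})=\int_0^1(Y_{3/2}-Y_\Delta)(1-\theta)\,|Y_{3/2}'(\theta)|\,d\theta\ge c_1\eta .
\]

\subsubsection{Proof of {\rm(iv)}} Let $Q(\theta):=(1-\theta)^2\theta^{-3/2-\gamma}$. This function is nonincreasing, and
\[
B(Q,Q)\le C\int_0^1\big(\theta(1-\theta)\big)^{-1/2-\gamma}d\theta<\infty .
\]
The first hypothesis gives $1+Y_{\Delta_i}\le(1+Y_{3/2})\e^{K(1-\theta)^2}$. Hence $Y_{\Delta_i}\le CQ$ and $I(\Delta_i)\le C$. The second hypothesis gives
\[
Y_{\Delta_1}-Y_{\Delta_2}\le(1+Y_{\Delta_1})\,\eta\,(\theta^{-\gamma}-1)(1-\theta)\le C\eta\,Q .
\]
Writing $Y=Y_{\Delta_1}+Y_{\Delta_2}$ and using the symmetry of $B$, we conclude that
\[
I(\Delta_1)-I(\Delta_2)=B(Y_{\Delta_1},Y)-B(Y_{\Delta_2},Y)\le C\eta\,B(Q,Y)\le C\eta\,B(Q,Q).
\]
This completes the proof. \qed

\end{document}
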